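\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\re}{Re}
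\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\begin{document}

\title{Pseudo-Anosov maps and Zariski dense orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Zariski dense orbit conjecture for every automorphism of the
$\SL_2$-character variety of a closed orientable surface of genus at least
two. For a pseudo-Anosov map, every point of Teichm\"uller space outside a
proper real-analytic subset has a Zariski dense orbit, and so does every
nearby complex character. The proof shows that invariant subvarieties are
preserved by shearing along the two invariant laminations. A finiteness
theorem for the expansion of the length of one lamination in shear
coordinates for the other then shows that these flows span the tangent space.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
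An automorphism of an irreducible complex variety has a Zariski dense orbit
as soon as it fixes no nonconstant rational function \cite{AC}. Over
$\overline\QQ$ the same statement is open in general: countably many
invariant subvarieties might cover all the algebraic points.

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$. Its
\emph{character variety}
\[
 X=\Hom(\pi_1\Sigma,\SL_2)/\!/\SL_2
\]
is a geometrically irreducible affine variety over $\QQ$ of dimension
$N=6g-6$ \cite{RBC}. Its ring of functions is generated by the traces
$\tr_\gamma$, for $\gamma\in\pi_1\Sigma$, and the mapping class group acts on
it by automorphisms defined over $\QQ$.

We prove that every pseudo-Anosov mapping class has a rational point with
Zariski dense orbit in $X$. We make no assumption on its singularities or on
its action on homology. This settles the Zariski dense orbit conjecture for
all automorphisms of $X$.

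\subsection{Invariant subvarieties and Teichm\"uller space}
Lifting holonomies from $\mathrm{PSL}_2(\RR)$ to $\SL_2(\RR)$ identifies the
Teichm\"uller space $\TT$ of $\Sigma$ with a component of $X(\RR)$ contained
in the smooth locus. We fix one such component. A closed subvariety $Y$ is
\emph{periodic} under an automorphism $f$ if $f^m(Y)=Y$ for some $m\geq1$.

\begin{theorem}[Dense orbits near Teichm\"uller space]\label{thm:main}
Let $f$ be a pseudo-Anosov mapping class of $\Sigma$. There is a subset
$\UU\subset X(\CC)$, open in the Euclidean topology, such that
\begin{enumerate}
\item $\UU$ contains the complement in $\TT$ of a proper real-analytic subset;
\item $\UU$ meets no proper $f$-periodic subvariety of $X_\CC$.
\end{enumerate}
In particular, the forward orbit of every point of $\UU$ is Zariski dense.
\end{theorem}

An exceptional set is necessary in general. If $f$ commutes with a mapping
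class of finite order acting nontrivially on $\TT$, the fixed locus of that
class is a proper invariant subvariety meeting $\TT$.

The closest earlier results concern the two-dimensional relative character
varieties of the four-punctured sphere and the punctured torus, whose dynamics
and invariant curves were studied by Cantat--Loray \cite{CL} and Cantat
\cite{Cantat}. In higher genus, Hadari \cite{Hadari} computed the algebraic
entropy of mapping classes on character varieties, and Dumas--Kent \cite{DK}
proved that Bers slices are Zariski dense.

\subsection{The Zariski dense orbit conjecture}
The conjecture asserts that a dominant rational self-map of an irreducible
variety over an algebraically closed field of characteristic zero either fixes
a nonconstant rational function or has a Zariski dense orbit. It was formulated
by Medvedev--Scanlon \cite{MedS} and Amerik--Bogomolov--Rovinsky \cite{ABR},
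extending a conjecture of Zhang \cite{Zhang}.

Known cases include coordinatewise polynomial maps \cite{MedS}, regular
self-maps of abelian and semiabelian varieties \cite{GSc,GSa}, and
endomorphisms of projective surfaces \cite{Xie}. Matsuzawa--Xie \cite{MX} treat
birational maps whose third dynamical degree is smaller than the first. That
condition fails for a pseudo-Anosov map on $X$: the first dynamical degrees of
$f$ and $f^{-1}$ both equal the stretch factor, and the dynamical degrees are
log-concave.

\begin{theorem}[Dense orbits of rational points]\label{thm:zdo}
Let $k\subset\CC$ be algebraically closed, and let $F$ be an automorphism of
$X_k$. Exactly one of the following holds:
\begin{enumerate}
\item $F$ fixes a nonconstant regular function on $X_k$;
\item some point of $X(\QQ)$ has Zariski dense forward orbit under $F$.
\end{enumerate}
The second case occurs if and only if a positive power of $F$ is induced by a
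pseudo-Anosov mapping class.
\end{theorem}

\subsection{Trace identities along an orbit}
The dynamical Mordell--Lang theorem for \'etale maps turns density into a
finiteness statement.

\begin{theorem}[Finiteness of trace identities]\label{thm:traces}
Let $f$ and $\UU$ be as in Theorem~\ref{thm:main}. For every $\rho\in\UU$ and
every nonzero $P\in\CC[X]$, the equation $P(f^n\rho)=0$ has finitely many
solutions $n\in\ZZ$. In particular, if $S\in\UU\cap\TT$ and $\gamma,\gamma'$
are nonisotopic essential simple closed curves, then $f^n\gamma$ and
$f^n\gamma'$ have the same length on $S$ for only finitely many $n$.
\end{theorem}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}
Let $\mu$ and $\nu$ be the invariant laminations of $f$, and let $Y$ be a
Zariski closed invariant set. We use the shear coordinates of Thurston
\cite{Thurston} and Bonahon \cite{Bonahon}, in which a power of $f$ acts
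linearly. This linear map can have a large fixed space. For instance, the
shapes of the complementary polygons of $\mu$ are invariant analytic functions
on $\TT$. Thus the linear model alone does not give density.

\paragraph{Expansion of traces.}
We attach to each $S\in\TT$ a relative cohomology class $\iota(S)$ on the
orientation double cover. Every trace is a convergent Laurent series in the
exponentials of the periods of $\iota(S)$. This is a form of the
nonabelianization of Gaiotto--Moore--Neitzke \cite{GMN}; see Fenyes
\cite{Fenyes} for closed surfaces and Calderon--Farre \cite{CF} for related
coordinates.

\paragraph{Invariance under shearing.}
If such a series vanishes along an orbit, then so do its homogeneous parts.
This step is analogous to the vanishing theorems of Mahler's method
\cite{Masser,CZ}. We then apply the Mordell--Lang theorem to the orbit, as in
\cite{GSc,GSa}. It follows that $Y$ is preserved by the translations in a
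certain subspace $V$ of the shear coordinates for $\mu$. By symmetry, $Y$ is
preserved by the earthquake along $\nu$, which is the Hamiltonian flow of the
length $\ell_\nu$.

\paragraph{The length of the transverse lamination.}
Far out in the directions of $V$, the function $\ell_\nu$ is a linear form plus
a series of Laurent polynomials $H_\kappa$. This series is the cluster
expansion of a sum over families of disjoint intervals on a leaf of $\nu$.

\paragraph{Finiteness of level sets.}
We prove that the $H_\kappa$ have finite common level sets transversally to
$V$; see Proposition~\ref{prop:finite}. Hence, at a general point, $V$ and the
translates of the earthquake field of $\nu$ span the tangent space. An
invariant closed set through such a point has nonempty interior.

\section*{Use of generative AI}
\addcontentsline{toc}{section}{Use of generative AI}
This manuscript was written by a generative AI system.

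\section{Flat structures and shear coordinates}\label{sec:prelim}
We use the standard theory of pseudo-Anosov maps \cite{FLP}. Let $\lambda>1$ be
the stretch factor of $f$. Represent $f$ by an affine homeomorphism of a
half-translation structure on $\Sigma$. The horizontal and vertical foliations
are minimal and uniquely ergodic, and have no saddle connections. A
\emph{prong} is a horizontal ray issuing from a singularity. It suffices to
prove Theorem~\ref{thm:main} for a power of $f$, so we assume that $f$
preserves $\TT$ and each prong.

\subsection{The invariant flat structure}

\begin{definition}[Periods]\label{def:periods}
Replace each singularity of $\Sigma$ by its circle of directions. Let $W$ be
the double cover of the resulting surface on which the forms $dx$ and $dy$ are
single-valued; it is disconnected if the foliations are orientable. Let
$\Pi\subset\partial W$ be the finite set of initial points of prongs, and put
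\[
 E=H^1(W,\Pi;\RR)^-,
\]
the anti-invariant part for the covering involution. We regard $dx$ and $dy$ as
elements of $E$. Let $\Lambda\subset E^*$ be the image of
$\frac12H_1(W,\Pi;\ZZ)$, and let $\GG$ be the complex torus with character
lattice $\Lambda$. A \emph{Laurent polynomial} is a regular function on $\GG$,
written as a finite sum $\sum a_ke^{-k(s)}$ with $k\in\Lambda$ and $s\in E_\CC$.
\end{definition}

Lift $f$ to $W$ so that it preserves the directions of the foliations, and let
$M$ be its action on $E$. It preserves $\Lambda$. Let $f$ act on both $E$ and
$\TT$ by push-forward, and name the two directions so that
\[
 M\,dx=\lambda\,dx,\qquad M\,dy=\lambda^{-1}dy .
\]
The lift is pseudo-Anosov with orientable foliations on each component. Hence
$\lambda^{\pm1}$ are simple eigenvalues of $M$, and all other eigenvalues have
modulus strictly between them. For absolute cohomology this is
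\cite[Theorem~5.3]{McMullen}, applied to the lift and its inverse; the boundary
contributes only roots of unity.

Let $p\in\QQ[t]$ be the least common multiple of the minimal polynomials of
$\lambda$ and $\lambda^{-1}$. Its roots are simple eigenvalues of $M$, so we
have a rational decomposition
\begin{equation}\label{eq:V}
 E=V\oplus V',\qquad V=\ker p(M),\qquad V'=\operatorname{im}p(M).
\end{equation}
Here $V$ is the smallest rational subspace containing $dx$ and $dy$.

Join the ends of a rightward horizontal segment of length $L$ in $W$ to $\Pi$
by paths of bounded length and winding. By unique ergodicity, the resulting
class in $E^*$ is $L\alpha+o(L)$, uniformly in the segment, for a fixed
$\alpha\in E^*$. Upward vertical segments give $L\beta+o(L)$ in the same way.
The map $f$ preserves both kinds of segments, so $\alpha$ and $\beta$ are
eigenforms of $M$. Since $\alpha(dx)=\beta(dy)=1$, we obtain
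\begin{equation}\label{eq:cycles}
 \alpha\circ M=\lambda\alpha,\qquad \beta\circ M=\lambda^{-1}\beta,\qquad
 \alpha|_{V'}=\beta|_{V'}=0 .
\end{equation}

\begin{definition}[Crossings]\label{def:crossings}
Let $I$ be an upward vertical segment or ray in the interior of $W$, with no
endpoint on a prong. A \emph{crossing} is a point $z\in I$ lying on a prong.
This prong is unique, because there are no horizontal saddle connections. Let
$d_z>0$ be the length of the prong up to $z$, and let $y_z$ be the height of $z$
on $I$. The crossing is \emph{left} or \emph{right} according to the side from
which the prong arrives. Its \emph{position} in $\RR^2$ is $(-d_z,y_z)$ or
$(d_z,y_z)$, respectively.

For two crossings, $[z,z']\in\Lambda$ is the class of the path which follows the
prong from $\Pi$ to $z$, follows $I$ to $z'$, and returns along the prong of
$z'$ to $\Pi$. For $k\in\Lambda$, put $\hol(k)=(k(dx),k(dy))$.
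\end{definition}

Thus $[z,z']+[z',z'']=[z,z'']$, and $\hol[z,z']$ is the position of $z'$ minus
the position of $z$.

\begin{lemma}[Classes of crossings]\label{lem:crossings}
A vertical segment of length at most one has $O(1+R)$ crossings with
$d_z\leq R$, uniformly in the segment. On every $I$, the left crossings and the
right crossings are both dense, and the classes $[z,z']$ span $E^*$.
\end{lemma}

\begin{proof}
A horizontal and a vertical segment of length one meet in a bounded number of
points. This gives the first assertion. The second holds because each prong is
dense in its component of $W$, and each component has prongs of both directions.

The first-return loops of the horizontal flow to $I$ generate the first homology
of the component containing $I$. A dense prong runs along each of these loops.
Each loop is therefore $\pm[z,z']$ for two successive crossings of that prong.
Crossings of different prongs join the points of $\Pi$ in this component. Thus
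the paths in Definition~\ref{def:crossings} generate its relative homology.
Finally, an anti-invariant class is determined by its restriction to one
component.
\end{proof}

\subsection{Shear coordinates}
Let $\mu$ and $\nu$ be the measured geodesic laminations obtained by
straightening the horizontal and the vertical leaves. The complementary regions
of $\mu$ are ideal polygons, with one spike for each prong. Adding diagonals
gives a maximal lamination $\hat\mu$. The map $f$ preserves $\hat\mu$ and each
diagonal. Let $\HH$ be the space of real transverse cocycles for $\hat\mu$, with
Thurston's symplectic form $\omega$.

\begin{theorem}[Bonahon, S\"ozen--Bonahon]\label{thm:shear}
The shearing cocycle defines a real-analytic open embedding
$\sigma:\TT\to\HH$ with the following properties.
\begin{enumerate}
\item With a suitable sign convention,
$\ell_\mu(S)=\omega(\sigma(S),\mu)$. The image of $\sigma$ is the half-space
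on which this linear form is positive.
\item The form $\sigma^*\omega$ is a nonzero constant multiple of the
Weil--Petersson form.
\end{enumerate}
\end{theorem}

See \cite[Theorems~A, E and~20]{Bonahon} and \cite{SB}. The image is a
half-space because every transverse measure for $\hat\mu$ is a multiple of
$\mu$. It follows that translations in $\HH$ are symplectic. It also follows
that the Hamiltonian flow of $\ell_\mu$ is translation by multiples of $\mu$.

The map $f$ is linear in these coordinates. The cocycles vanishing on the
diagonals form the space $\HH(\mu)$ of transverse cocycles for $\mu$, and $f$
acts trivially on $\HH/\HH(\mu)$. Train-track weights and Lefschetz duality give
the usual equivariant identification
\begin{equation}\label{eq:duality}
 \HH(\mu)=H_1(W;\RR)^-=H^1(W,\partial W;\RR)^-\subset E.
\end{equation}
Up to one global sign, the value of a cocycle on $[z,z']$, for $y_z<y_{z'}$, is
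its mass on the transversal from $z$ to $z'$. In particular $\mu=\pm dy$. The
eigenvalues of $M$ on $E/\HH(\mu)$ are roots of unity, so $V\subset\HH(\mu)$.
As in \eqref{eq:V}, we obtain an invariant decomposition
\[
 \HH=V\oplus V'',\qquad \sigma=\sigma_V+\sigma''.
\]
The spectrum of $f$ on $V$ is stable under inversion and disjoint from its
spectrum on $V''$. Hence $V$ and $V''$ are $\omega$-orthogonal.

\subsection{The horocyclic class}
Fix $S\in\TT$, and work locally in the universal cover. The horizontal leaf
through an interior point of $W$ determines a geodesic of $\mu$, oriented by
$dx$. A point on a prong determines the two sides of a spike, which we identify
along the horocycles centered at their common end.

The leaves of $\mu$ met by a vertical segment are separated only by spikes, one
for each crossing. The horocyclic arcs across these spikes extend to a foliation
orthogonal to $\mu$. Following it gives an isometry between the first and last
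leaves; see \cite[Section~2]{Bonahon}. Along a horizontal segment we use the
identity of the geodesic. This \emph{horocyclic transport} depends only on the
homotopy class of a path in $W$.

\begin{definition}[Horocyclic class]\label{def:iota}
For $a\in\Pi$, let $o_a$ be the point on the sides of the corresponding spike
at which the horocyclic arc between them has length one. To a path from
$a\in\Pi$ to $b\in\Pi$, assign the signed distance from the transport of $o_a$
to $o_b$. This assignment is additive, and the covering involution changes its
sign. It therefore defines a class $\iota(S)\in E$.
\end{definition}

Let $I$ be a vertical segment, and choose a point $o$ on its first leaf. Let
$h_z$ be the length of the horocyclic arc which the transport of $o$ follows
across the spike of $z$. The sum $\sum h_z$ is finite, since it is at most the
length of the whole orthogonal arc. Put $s=\iota(S)$, and suppose that $o$ is the
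transport of some $o_a$ along a fixed path. Horocyclic lengths decay
exponentially along a spike, so
\begin{equation}\label{eq:width}
 h_z=e^{-k_z(s)} .
\end{equation}
Here $k_z\in\Lambda$ is the class of the path formed by the prong of $z$, a part
of $I$, and the fixed path. It is oriented so that the prong is traversed
rightward. In particular,
\begin{equation}\label{eq:pair}
 h_zh_{z'}=e^{-[z,z'](s)}
 \qquad\text{if $z$ is left and $z'$ is right.}
\end{equation}

Identify unit tangent vectors of the hyperbolic plane with elements of
$\mathrm{PSL}_2(\RR)$. Transport along $I$ multiplies the vector tangent to the
leaf at $o$, on the right, by
\begin{equation}\label{eq:product}
 U_I=\prod_z(1+h_zN_z),\qquad
 N_{\mathrm{left}}=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
 N_{\mathrm{right}}=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\end{equation}
where the factors are ordered by height. We have chosen the orientation of the
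hyperbolic plane which makes the signs positive. To see \eqref{eq:product}, note
that the unit normals to the orthogonal arc form a Lipschitz path in
$\mathrm{PSL}_2(\RR)$. Its logarithmic derivative is $N_z$ in the spike of $z$,
and $\mu$ meets the arc in a set of measure zero.

\begin{proposition}[Comparison with shear coordinates]\label{prop:iota}
Choose the sign in \eqref{eq:duality} suitably. Then
\begin{enumerate}
\item $\iota(fS)=M\iota(S)$;
\item $\iota=\sigma_V+\eta(\sigma'')$ for a real-analytic map $\eta:V''\to V'$;
\item $\sigma(\TT)$ is the half-space $\alpha(\sigma_V)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (i) is the naturality of the construction.

The linear form $\ell_\mu$ on $\HH$ is an eigenform of $f$ with eigenvalue
$\lambda$ or $\lambda^{-1}$. It vanishes on $\mu=\pm dy$. It is therefore a
nonzero multiple of $\alpha(\sigma_V)$.

Consider two crossings $z,z'$, and the two polygon sides which face one another
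along the transversal between them. The shearing cocycle measures the
horocyclic offset between the base points of these sides. These base points are
the feet of the perpendiculars from the opposite vertices of the adjacent
triangles of $\hat\mu$. The number $[z,z'](\iota(S))$ measures the same offset
between the points $o_a$. The two numbers differ by real-analytic functions of
the shapes of the two polygons, that is, of the shears on their diagonals.

By Lemma~\ref{lem:crossings}, $\iota$ is therefore real-analytic. Moreover,
adding $v\in\HH(\mu)$ to $\sigma$ adds $v$ to $\iota$. Hence $\iota-\sigma_V$
depends only on $\sigma''$. Let $e(S)$ be its component in $V$. Since
$\sigma(fS)-\sigma(S)\in\HH(\mu)$, we have $e(S)=e(fS)=Me(S)$. As $1$ is not an
eigenvalue on $V$, this gives $e=0$ and proves (ii).

Finally, \eqref{eq:width} gives $h_z=\exp(-d_z\alpha(\iota(S))+o(d_z))$. The
$h_z$ are bounded, so $\alpha(\sigma_V)=\alpha(\iota(S))\geq0$ on $\TT$. This
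determines the sign of the multiple above and proves (iii).
\end{proof}

We write $\beta(S)$ for $\beta(\iota(S))=\beta(\sigma_V(S))$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We keep the notation of Section~\ref{sec:prelim} and fix dual norms on $E_\CC$
and $E^*_\CC$.

\subsection{Expansion of trace functions}

\begin{definition}[Admissible series]\label{def:admissible}
A formal series $\Psi=\sum_{k\in\Lambda}a_ke^{-k}$ is \emph{admissible} if there
are constants $C,C'>0$ such that
\[
 \|k\|\leq C\,k(dx)+C'\quad\text{whenever }a_k\neq0,
 \qquad\text{and}\qquad \sum_k|a_k|e^{-k(dx)}<\infty .
\]
Its \emph{homogeneous parts} are the Laurent polynomials
$\Psi_c=\sum_{k(dx)=c}a_ke^{-k}$.
\end{definition}

Admissible series form a ring. Only finitely many nonzero $\Psi_c$ have $c$
below a given bound. Let $s=t\,dx+s'$ with $\|s'\|\leq\varepsilon\re t$. On the
support of $\Psi$ we have
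\[
 \re k(s)\geq\bigl((1-\varepsilon C)\,k(dx)-\varepsilon C'\bigr)\re t .
\]
Thus $\Psi$ converges absolutely and locally uniformly when $\varepsilon$ is
small and $\re t$ is large. For each $c_0$, the same inequality gives
\begin{equation}\label{eq:tail}
 \sum_{c\geq c_0}|\Psi_c(t\,dx+s')|\leq e^{-(c_0-o(1))\re t}
 \qquad\text{as }\re t\to\infty\text{ with }\|s'\|=o(\re t).
\end{equation}

\begin{proposition}[Trace expansion]\label{prop:expansion}
For each $P\in\CC[X]$ there is an admissible series $\Psi$ such that
$P(S)=\Psi(\iota(S))$, with absolute convergence, for all $S\in\TT$. In
particular, $\iota$ is injective.
\end{proposition}

\begin{proof}
It suffices to treat $P=\tr_\gamma$. Represent $\gamma$ by finitely many
horizontal and vertical segments avoiding the singularities, with corners off
the prongs. Lift this path to $W$, and join its initial point to $\Pi$. Up to
sign and conjugacy, the holonomy of $\gamma$ is
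\[
 U_{I_1}^{\pm1}\cdots U_{I_r}^{\pm1}\,
 \diag\bigl(e^{k(s)},e^{-k(s)}\bigr)
 \begin{pmatrix}0&1\\-1&0\end{pmatrix}^{j},
 \qquad s=\iota(S).
\]
Here the $I_i$ are the vertical segments, $k\in\Lambda$ is fixed, and $j$ is $0$
or $1$ according as the lifted path closes or not. The overall sign is constant
on $\TT$ by continuity.

For a fixed segment, the classes in \eqref{eq:width} satisfy $k_z(dx)=d_z+O(1)$
and $\|k_z\|=O(1+d_z)$. By Lemma~\ref{lem:crossings}, there is a $C$ with
$\|k_z\|\leq Ck_z(dx)$ for all but finitely many $z$, and
$\prod_z(1+e^{-k_z(dx)})<\infty$. Each crossing occurs at most once in a term of
the expanded product \eqref{eq:product}. The entries of $U_I^{\pm1}$ are
therefore admissible. They converge absolutely at $\iota(S)$ because
$\sum h_z<\infty$.
\end{proof}

\subsection{Invariance under shearing}\label{sec:shearing}
We use two general results. The global \L{}ojasiewicz inequality \cite{JKS}
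states that, if polynomials $Q_1,\ldots,Q_r$ on $\CC^m$ have common zero set
$Z$, then there are $C,q>0$ with
\begin{equation}\label{eq:loj}
 \min\{1,\dist(u,Z)\}^q\leq C(1+\|u\|)^q\max_i|Q_i(u)|
 \qquad(u\in\CC^m).
\end{equation}
Laurent's theorem \cite{Laurent} states that the Zariski closure of a subset of
a finitely generated subgroup of a complex torus $(\CC^*)^m$ is a finite union
of cosets of subtori.

\begin{lemma}[Rapid decay implies vanishing]\label{lem:decay}
Let $s'\in E_\CC$ satisfy $\alpha(s')=0$, and let $Q$ be a Laurent polynomial.
If $Q(M^ns')=O(e^{-\delta\lambda^n})$ as $n\to+\infty$ for some $\delta>0$, then
$Q(M^ns')=0$ for all $n\in\ZZ$.
\end{lemma}

\begin{proof}
Since $\|M^ns'\|=o(\lambda^n)$, every monomial has size $e^{o(\lambda^n)}$ at
$M^ns'$. The Laurent polynomials satisfying the hypothesis therefore form an
ideal. This ideal is stable under $M^{\pm1}$, and so is its zero set
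$Z\subset\GG$.

Embed $\GG$ in affine space by a basis of characters and their inverses. Apply
\eqref{eq:loj} to the equations of $\GG$ and to generators of the ideal. We
obtain $\delta'>0$ and $\epsilon_n\in E_\CC$ with
\[
 \|\epsilon_n\|=O(e^{-\delta'\lambda^n}),\qquad \exp(M^ns'+\epsilon_n)\in Z .
\]
Then $\exp(s'+M^{-n}\epsilon_n)\in Z$. As $\|M^{-n}\|$ grows only exponentially,
$M^{-n}\epsilon_n\to0$. Thus $\exp s'$ and its whole orbit lie in $Z$.
\end{proof}

Since $\TT$ is open in the real points of the smooth locus of $X$, the map
$\sigma$ extends to holomorphic coordinates on $X(\CC)$ near each point of
$\TT$. We extend $\iota$, length functions, and $\omega$ in the same way.

\begin{proposition}[Invariance under shearing]\label{prop:saturation}
Let $S,S'\in\TT$ satisfy $\sigma(S')-\sigma(S)\in V$ and $\beta(S)\neq0$. There
are neighborhoods $B$ of $S$ and $B'$ of $S'$ in $X(\CC)$ with the following
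property. If $Y\subset X_\CC$ is Zariski closed and $f(Y)=Y$, then
\[
 \rho\in Y\cap B,\quad \rho'\in B',\quad \sigma(\rho')-\sigma(\rho)\in V_\CC
 \qquad\Longrightarrow\qquad \rho'\in Y .
\]
\end{proposition}

\begin{proof}
Take for $B$ and $B'$ small balls in the coordinates $\sigma$. We may assume
that $\iota=\sigma_V+\eta(\sigma'')$ is bounded on both, that
$\re\alpha(\iota)$ has a positive lower bound on both, and that
$\re\beta(\iota)\neq0$ on $B$. Put $s=\iota(\rho)$. Then $\iota(\rho')=s+v$ with
$v\in V_\CC$.

Let $P$ vanish on $Y$, and let $\Psi$ be its series. For all large $n$, the
series $\Psi(M^n\iota)$ converges uniformly on $B\cup B'$. It equals
$P\circ f^n$ at the real points, hence on both balls. In particular,
$\Psi(M^ns)=0$ for large $n$.

We claim that every $\Psi_c$ vanishes on $\{M^ns:n\in\ZZ\}$. Otherwise, let $c$
be the least degree for which this fails. Write $s=\alpha(s)\,dx+s'$, so that
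\[
 \Psi_c(M^ns)=e^{-c\alpha(s)\lambda^n}\Psi_c(M^ns').
\]
The parts of smaller degree vanish on the orbit, and \eqref{eq:tail} bounds
those of larger degree. Hence $\Psi_c(M^ns')=O(e^{-\delta\lambda^n})$ for some
$\delta>0$. By Lemma~\ref{lem:decay}, this contradicts the choice of $c$.

The points $\exp(M^ns)$ lie in a finitely generated subgroup of $\GG$, because
their coordinates are monomials in those of $\exp s$. By Laurent's theorem, a
component of their Zariski closure through $\exp s$ is a coset $\exp(s)\GG_1$.
Some power $M^m$, with $m\geq1$, preserves this coset. It then preserves the
subtorus $\GG_1$, and $\exp(M^ms-s)\in\GG_1$.

The Lie algebra of $\GG_1$ is the complexification of a rational subspace
$E_1\subset E$. This subspace is stable under $M^m$ and contains $(M^m-1)\re s$.
That vector has nonzero components along $dx$ and $dy$, and $\lambda^{\pm m}$
are simple eigenvalues of $M^m$. Thus $E_1$ contains $dx$ and $dy$, and hence
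$V$.

It follows that $\Psi_c(M^n(s+v))=0$ for all $c$ and $n$. Therefore
$P(f^n\rho')=0$ for large $n$. Applying this to finitely many equations of $Y$
gives $f^n\rho'\in Y$, and so $\rho'\in Y$.
\end{proof}

\subsection{The length of the transverse lamination}\label{sec:length}
Fix a short horizontal segment $J\subset W$ which does not lie on a prong. Fix
an upward vertical ray $I$ which starts on $J$ and never reaches the boundary.
Let $I_T$ be its initial segment of length $T$. Throughout, $T$ tends to infinity
along the return times to $J$.

Closing $I_T$ inside $J$ gives a loop $\gamma_T$. By unique ergodicity,
$\gamma_T/T$ converges as a geodesic current on $\Sigma$ to a multiple of $\nu$.
We normalize $\nu$ so that
\begin{equation}\label{eq:normalization}
 \ell_\nu(S)=\lim_{T\to\infty}\ell_{\gamma_T}(S)/T .
\end{equation}

\begin{definition}[Rods]\label{def:rods}
A \emph{rod} is a pair $r=(z,z')$ of crossings of $I$, with $z$ left, $z'$
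right, and $y_z<y_{z'}$. We also write $r$ for its class $[z,z']$. Its holonomy
is $(d_z+d_{z'},\,y_{z'}-y_z)\in\RR_{>0}^2$, and its \emph{size} $|r|$ is the
sum of these two coordinates. Two rods \emph{overlap} if the corresponding
closed subintervals of $I$ meet. For weights $w(r)$, put
\[
 Z_T(w)=\sum_{\mathcal R}\ \prod_{r\in\mathcal R}w(r),
\]
where $\mathcal R$ runs over the finite sets of pairwise nonoverlapping rods in
$I_T$, including the empty set.
\end{definition}

A rod joins two distinct singularities in the universal cover of $\Sigma$, so
its size is at least the length of the shortest saddle connection. Consequently
$\|r\|\leq C|r|$, and only finitely many classes of rods have bounded size. By
Lemma~\ref{lem:crossings}, the number of rods of size at most $R$ meeting a given
unit interval is bounded by a fixed polynomial in $R$.

We shall also use the existence of frequencies. Fix $R$ and a crossing $z$ with
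$d_z\leq R$. Consider the crossings $z'$ with $d_{z'}\leq R$ and
$|y_{z'}-y_z|\leq R$, together with their sides and the classes $[z,z']$. This
pattern is a step function of the location of $z$ on the initial segments of
length $R$ of the prongs. By unique ergodicity, $I$ crosses each subinterval of
these segments with a positive limiting frequency. Thus every configuration of
rods of bounded size has a limiting frequency along $I$. Every class of rod
which occurs has positive frequency, since a rod persists under small horizontal
displacements.

The formal series $\log Z_T(w)$ is a sum over \emph{clusters}, that is, finite
multisets of rods with connected union. The term of a cluster is the product of
its weights times a rational number depending only on the multiplicities and the
overlaps. We use the Koteck\'y--Preiss criterion \cite{KP}, in the form
\cite[Theorem~5.4]{FV}. Suppose that $A(r)\geq0$ and
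\begin{equation}\label{eq:KP}
 \sum_{r'\text{ overlapping }r}|w(r')|e^{A(r')}\leq A(r)\qquad\text{for all }r.
\end{equation}
Then the series converges to a logarithm of $Z_T(w)$, and the sum of the
absolute values of its terms is at most $\sum_{r\subset I_T}|w(r)|e^{A(r)}$.

Take $w(r)=e^{-r(s)}$ and write $Z_T(s)$. For $\kappa\in\RR^2_{>0}$, let
$(\log Z_T)_\kappa$ be the sum over the clusters with total holonomy $\kappa$.
Since frequencies exist, the limit
\begin{equation}\label{eq:H}
 H_\kappa=\lim_{T\to\infty}\frac1T(\log Z_T)_\kappa
\end{equation}
exists and is a Laurent polynomial. A bounded set contains only finitely many
$\kappa$ with $H_\kappa\neq0$, and
\begin{equation}\label{eq:homogeneous}
 H_\kappa(s+a\,dx+b\,dy)=e^{-a\kappa_1-b\kappa_2}H_\kappa(s).
\end{equation}

\begin{proposition}[Expansion of the transverse length]\label{prop:length}
For every bounded $D\subset E_\CC$ there is a $K>0$ such that
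$\sum_\kappa H_\kappa$ converges absolutely and uniformly on
\[
 D_K=\{s+a\,dx+b\,dy:\ s\in D,\ a,b\geq K\},
\]
and such that, for every $S\in\TT$ with $\iota(S)\in D_K$,
\begin{equation}\label{eq:length}
 \ell_\nu(S)=\beta(S)+2\sum_\kappa H_\kappa(\iota(S)).
\end{equation}
\end{proposition}

\begin{proof}
By the counting estimates above, \eqref{eq:KP} holds with $A(r)=1+|r|$ and
$w(r)=e^{-K_0|r|}$ for a large $K_0$. The resulting bound is $O(T)$. If $K$ is
large, then $\re r(s)\geq(K_0+1)|r|$ on $D_K$. The clusters of total size at
least $R$ therefore contribute $O(Te^{-R})$ on $D_K$. This proves the
convergence, and shows that
\begin{equation}\label{eq:pressure}
 \lim_{T\to\infty}\frac1T\log Z_T(s)=\sum_\kappa H_\kappa(s)\qquad(s\in D_K).
\end{equation}

Now let $s=\iota(S)\in D_K$. Increasing $K$, we may assume $\beta(s)>0$. Fix a
point $o$ on the geodesic corresponding to $J$. Up to sign and conjugacy, the
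holonomy of $\gamma_T$ is
\[
 U\diag(e^{\tau/2},e^{-\tau/2}),\qquad U=U_{I_T},\qquad
 \tau=[\gamma_T](s)=T\beta(s)+o(T).
\]
Expand \eqref{eq:product}. The terms of $U_{11}$ are indexed by sequences of
crossings which alternate left, right, \dots, left, right. By \eqref{eq:pair},
$U_{11}=Z_T(s)$. The nonconstant terms of $U_{22}$ begin with a right crossing
and end with a left one. Hence
\[
 0\leq U_{22}\leq1+\Bigl(\sum_{z\text{ right}}h_z\Bigr)\,Z_T(s)\,
 \Bigl(\sum_{z\text{ left}}h_z\Bigr).
\]
For large $K$, equation \eqref{eq:width} gives $h_z=O(e^{-d_z-y_z})$ for right
crossings. Measuring from the top of $I_T$, it gives
$h_z=O(e^{\tau}e^{-d_z-(T-y_z)})$ for left crossings. The implied constants do
not depend on $T$. The two sums are thus $O(1)$ and $O(e^\tau)$.

Consequently $|\tr_{\gamma_T}(S)|$ lies between two positive constant multiples
of $e^{\tau/2}Z_T(s)$, and
\[
 \ell_{\gamma_T}(S)=\tau+2\log Z_T(s)+O(1).
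\]
Now apply \eqref{eq:normalization} and \eqref{eq:pressure}.
\end{proof}

\subsection{Finiteness of level sets}
Let $\GG'\subset\GG$ be the subtorus with Lie algebra $V'_\CC$. Many clusters
can have the same holonomy, so the terms of a single $H_\kappa$ can cancel. The
next proof shows that the leading terms cannot cancel for all $\kappa$ at once.

\begin{proposition}[Finiteness of level sets]\label{prop:finite}
On each coset of $\GG'$, the common level sets of the functions $H_\kappa$ are
finite.
\end{proposition}

\begin{proof}
A level set is Zariski closed. Suppose that it contains an irreducible curve
$\Gamma$. We show that $e^{-r}$ is constant on $\Gamma$ for every rod $r$, and
then that this is impossible.

\smallskip\noindent\emph{Critical rods.}
Suppose that some $e^{-r}$ is nonconstant. It has a pole at a point of the
smooth projective model of $\Gamma$. Choose a uniformizer $t$ there, and write
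\[
 e^{-k}|_\Gamma=\chi(k)\,t^{-u(k)}(1+O(t)),\qquad k\in\Lambda .
\]
Then $\chi:\Lambda\to\CC^*$ and $u:\Lambda\to\ZZ$ are homomorphisms. The
characters trivial on $\GG'$ are constant on $\Gamma$, so $u\in V'$. A rod is
represented by two horizontal segments and a vertical one. Hence
\eqref{eq:cycles} gives $u(r)=o(|r|)$ as $|r|\to\infty$.

It follows that the nonempty set
\[
 \{\hol(r)/u(r):\ u(r)>0\}\subset\RR^2_{>0}
\]
has only finitely many points in each bounded region. Choose a linear form
$\varphi$ with positive coefficients which attains its minimum on this set at a
single point $\theta$, and scale it so that $\varphi(\theta)=1$. The linear
function $\psi=\varphi\circ\hol-u$ is nonnegative on all rods.

Call a rod \emph{critical} if $\psi(r)=0$. Critical rods exist, their sizes are
bounded, and their holonomies are positive multiples of $\theta$.

\smallskip\noindent\emph{Leading coefficients.}
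The monomial of a cluster of holonomy $\kappa$ has a pole of order at most
$\varphi(\kappa)$. Equality holds exactly when all its rods are critical. Let
$\overline H_\kappa$ be the number defined by \eqref{eq:H} with weight $\chi(r)$
on the critical rods and weight zero on the others. It is the coefficient of
$t^{-\varphi(\kappa)}$ in $H_\kappa|_\Gamma$. Since $H_\kappa$ is constant on
$\Gamma$ and $\varphi(\kappa)>0$,
\begin{equation}\label{eq:leading}
 \overline H_\kappa=0\qquad\text{for all }\kappa .
\end{equation}

\smallskip\noindent\emph{Blocks.}
Suppose that critical rods $(z_1,z_1')$ and $(z_2,z_2')$ overlap. Both left
crossings then lie below both right crossings, so $(z_1,z_2')$ and $(z_2,z_1')$
are rods. Moreover,
\[
 [z_1,z_2']+[z_2,z_1']=[z_1,z_1']+[z_2,z_2'] .
\]
As $\psi\geq0$ on rods, the two new rods are critical too. The positions of the
four crossings therefore lie on one line of direction $\theta$.

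Call a connected component of the overlap graph of the critical rods a
\emph{block}. The positions of all crossings in a block lie on one line, and
$\psi[z,z']=0$ for any two of them. This line has positive slope, so all left
crossings of the block lie below all its right crossings. Thus every left--right
pair in the block is a critical rod, and any two rods of the block overlap.
In particular, blocks have bounded size. They fall into finitely many types,
each with a limiting frequency, and some type has positive frequency.

Give a critical rod the weight $\chi(r)e^{-\zeta|r|}$, and the other rods weight
zero. Then $Z_T$ is a product over blocks. Apart from boundedly many factors at
the ends of $I_T$, the factor of a block $\mathcal B$ is
\[
 Z_{\mathcal B}(\zeta)=1+\sum_{r\in\mathcal B}\chi(r)e^{-\zeta|r|}.
\]
The block has a unique rod of greatest size, joining its lowest crossing to its
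highest. Hence $Z_{\mathcal B}$ is nonconstant. It is entire of exponential type
and tends to $1$ as $\zeta\to+\infty$. By Hadamard's factorization theorem, it
has a zero in $\CC$.

For large real $\zeta$, equation \eqref{eq:leading} gives
\[
 0=\sum_\kappa\overline H_\kappa e^{-\zeta(\kappa_1+\kappa_2)}
  =\sum_{\mathcal B}m_{\mathcal B}\log Z_{\mathcal B}(\zeta),
\]
where the last sum runs over the types of frequency $m_{\mathcal B}>0$. Thus the
meromorphic function $\sum m_{\mathcal B}Z_{\mathcal B}'/Z_{\mathcal B}$
vanishes identically. But it has a positive residue at each zero of any
$Z_{\mathcal B}$. This contradiction shows that every $e^{-r}$ is constant on
$\Gamma$.

\smallskip\noindent\emph{Conclusion.}
Any two left crossings have a right crossing above both, and every right
crossing has a left crossing below it. Each $[z,z']$ is therefore an integral
combination of rods. By Lemma~\ref{lem:crossings}, the rods generate a subgroup
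of finite index in $\Lambda$. The characters in this subgroup cannot all be
constant on a curve.
\end{proof}

For $a,b\geq0$, let $\phi_{a,b}:\TT\to\TT$ be the translation of $\sigma$ by
$a\,dx+b\,dy$. By Theorem~\ref{thm:shear} and Proposition~\ref{prop:iota}, it is
a symplectic open embedding.

\begin{proposition}[Independent Hamiltonians]\label{prop:rank}
There are real-analytic functions $F_1,\ldots,F_N$ on $\TT$ with
$dF_1\wedge\cdots\wedge dF_N\not\equiv0$, each of which is either
$\omega(\sigma,v)$ with $v\in V$, or $\ell_\nu\circ\phi_{a,b}$ with $a,b\geq0$.
\end{proposition}

\begin{proof}
Consider the components of $\sigma_V$ together with the functions
$H_\kappa\circ\iota$. Suppose that their differentials span no cotangent space.
Near a point where their rank is maximal, the constant rank theorem gives a
nonconstant arc on which they are all constant. The injective map $\iota$ sends
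this arc into a coset of $V'$ and into a common level set of the $H_\kappa$.
Since $\exp$ is injective on $E$, this contradicts
Proposition~\ref{prop:finite}. So the differentials span $T^*_S\TT$ for some $S$.

Let $\xi\in T_S\TT$ annihilate the differentials of all functions of the two
stated kinds. The functions $\omega(\sigma,v)$ span the components of
$\sigma_V$, because $V$ and $V''$ are $\omega$-orthogonal. Hence
$d\sigma_V(\xi)=0$. Apply Proposition~\ref{prop:length} to a complex
neighborhood of $\iota(S)$ and differentiate term by term. By
\eqref{eq:homogeneous}, for all large $a$ and $b$,
\[
 0=d(\ell_\nu\circ\phi_{a,b})(\xi)
  =2\sum_\kappa e^{-a\kappa_1-b\kappa_2}\,d(H_\kappa\circ\iota)(\xi).
\]
Restrict to a ray in the $(a,b)$-plane on which the exponents are distinct. The
uniqueness of coefficients of Dirichlet series gives
$d(H_\kappa\circ\iota)(\xi)=0$ for all $\kappa$. Hence $\xi=0$, and we may
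choose the $F_j$ so that their differentials form a basis at $S$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:prelim} and Proposition~\ref{prop:saturation} also apply to
$f^{-1}$, with the flat structure turned through a right angle. This exchanges
$\mu$ and $\nu$. Let $V^\nu$ and $\beta^\nu$ be the analogues of $V$ and
$\beta$. The Hamiltonian flow of $\ell_\nu$ is translation by multiples of
$\nu\in V^\nu$ in the shear coordinates for $\nu$.

\smallskip\noindent\emph{The exceptional set.}
Choose $F_1,\ldots,F_N$ as in Proposition~\ref{prop:rank}. When $F_j$ is of the
second kind, write $F_j=\ell_\nu\circ\phi_j$. Let $\Omega$ be the set of
$S\in\TT$ at which
\[
 dF_1\wedge\cdots\wedge dF_N\neq0,\qquad \beta(S)\neq0,\qquad
 \beta(\phi_jS)\neq0,\qquad \beta^\nu(\phi_jS)\neq0
\]
for all such $j$. Each condition is the nonvanishing of a real-analytic function
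which is not identically zero. Hence $\TT\setminus\Omega$ is a proper
real-analytic subset.

\smallskip\noindent\emph{Flows preserving invariant sets.}
Fix $S\in\Omega$. Let $\Phi_j^t$ be the holomorphic Hamiltonian flow of $F_j$,
defined near $S$ in $X(\CC)$ for small $t\in\CC$. We claim that there are a
neighborhood $B$ of $S$ and an $\varepsilon>0$ such that
\begin{equation}\label{eq:flows}
 \Phi_j^t(Y\cap B)\subset Y\qquad(|t|<\varepsilon,\ 1\leq j\leq N)
\end{equation}
for every Zariski closed $Y$ with $f(Y)=Y$.

If $F_j$ is of the first kind, then $\Phi_j^t$ is a translation in $V_\CC$, and
we apply Proposition~\ref{prop:saturation} with $S'=S$. Otherwise, since
$\phi_j$ is symplectic, $\Phi_j^t$ is the composite of $\phi_j$, the Hamiltonian
flow of $\ell_\nu$, and $\phi_j^{-1}$. We apply
Proposition~\ref{prop:saturation} three times: for $f$ to the pair
$(S,\phi_jS)$, for $f^{-1}$ to the pair $(\phi_jS,\phi_jS)$, and for $f$ to the
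pair $(\phi_jS,S)$. The neighborhoods in that proposition do not depend on $Y$.
This proves \eqref{eq:flows}.

\smallskip\noindent\emph{Density.}
The Hamiltonian vector fields of the $F_j$ form a basis at $S$. Hence there is a
neighborhood $B_S$ of $S$ such that, for each $\rho\in B_S$, the map
\[
 (t_1,\ldots,t_N)\longmapsto\Phi_N^{t_N}\circ\cdots\circ\Phi_1^{t_1}(\rho)
\]
is a local biholomorphism at $0$, with all intermediate points in $B$ for small
$t_j$. If an invariant Zariski closed set $Y$ meets $B_S$, then by
\eqref{eq:flows} it contains a nonempty Euclidean open set. As $X$ is
irreducible, $Y=X_\CC$.

Put $\UU=\bigcup_{S\in\Omega}B_S$. The union of the iterates of a proper
periodic subvariety is a proper invariant closed set, so it does not meet $\UU$.
This proves (i) and (ii).

Finally, let $Y$ be the Zariski closure of the forward orbit of a point of
$\UU$. The descending sequence $f^n(Y)$ stabilizes. Since $f$ is an
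automorphism, $f(Y)=Y$. Therefore $Y=X_\CC$.
\end{proof}

\section{Dense orbits over a number field}
We use two further results. March\'e--Simon \cite{MarS} prove that the
automorphisms induced by mapping classes form a subgroup of finite index in the
automorphism group of $X_\CC$. Takeuchi \cite{Takeuchi} proves that every
cocompact torsion-free Fuchsian representation is a limit of representations
with rational entries. Thus $X(\QQ)\cap\TT$ is dense in $\TT$.

\begin{proof}[Proof of Theorem~\ref{thm:zdo}]
The two cases exclude one another, since an invariant regular function is
constant on the closure of each orbit. Choose $m\geq1$ such that $F^m$ is
induced by an orientation-preserving mapping class $f$.

If $f$ is pseudo-Anosov, then $\UU\cap\TT$ is open and nonempty in $\TT$, so it
contains a rational point. By Theorem~\ref{thm:main}, the forward orbit of this
point under $F^m$, and hence under $F$, is Zariski dense.

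Otherwise $f$ is periodic or reducible, by the Nielsen--Thurston classification
\cite{FLP}. After increasing $m$, we may assume that $f$ fixes an essential
simple closed curve $\gamma$. Then $F^m$ fixes the nonconstant function
$\tr_\gamma$. The coefficients of
\[
 \prod_{i=0}^{m-1}\bigl(t-\tr_\gamma\circ F^i\bigr)
\]
are $F$-invariant regular functions. They are not all constant, since
$\tr_\gamma$ takes infinitely many values.
\end{proof}

\begin{remark}[Scope]
The rational points with dense orbit under a given pseudo-Anosov map are dense
in $\TT$. Our argument uses the Fuchsian locus of a closed surface. It does not
treat relative character varieties of punctured surfaces, or groups of higher
rank.
\end{remark}

\section{Proof of the theorem on trace identities}

\begin{proof}[Proof of Theorem~\ref{thm:traces}]
For an \'etale self-map of a complex quasi-projective variety, the set of times
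$n\geq0$ at which an orbit meets a closed subvariety is the union of a finite
set and finitely many infinite arithmetic progressions \cite{BGT}. Apply this to
$f$, the point $\rho$, and the hypersurface $P=0$.

Suppose that $P(f^{j+mn}\rho)=0$ for all $n\geq0$, where $m\geq1$. The Zariski
closure of $\{f^{mn}\rho:n\geq0\}$ then lies in the zero set of $P\circ f^j$. It
is a proper $f^m$-invariant closed set containing $\rho$, contrary to
Theorem~\ref{thm:main}(ii). Hence there are finitely many solutions $n\geq0$.
The same argument for $f^{-1}$ treats $n\leq0$.

For the last assertion, take $P=\tr_\gamma^2-\tr_{\gamma'}^2$. This function is
nonzero because nonisotopic simple closed curves have different length functions
on $\TT$.
\end{proof}

\section*{Index of notation}
\addcontentsline{toc}{section}{Index of notation}
{\small
\begin{tabular}{@{}lp{.52\textwidth}l@{}}
\toprule
Symbol & Meaning & Reference\\
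\midrule
$W,\Pi$ & Blown-up orientation cover and initial points of prongs. & Definition~\ref{def:periods}\\
$E,\Lambda,\GG$ & Period space, character lattice, and torus. & Definition~\ref{def:periods}\\
$V,V'$ & Rational hull of $dx,dy$, and its invariant complement. & \eqref{eq:V}\\
$\alpha,\beta$ & Horizontal and vertical asymptotic cycles. & \eqref{eq:cycles}\\
$[z,z'],\hol$ & Class joining two crossings, and flat holonomy. & Definition~\ref{def:crossings}\\
$\sigma,\omega$ & Shear coordinates and symplectic form. & Theorem~\ref{thm:shear}\\
$\iota$ & Horocyclic class. & Definition~\ref{def:iota}\\
$h_z,U_I$ & Width of a spike and vertical transport matrix. & \eqref{eq:width}, \eqref{eq:product}\\
$r,|r|,Z_T$ & Rod, its size, and the sum over disjoint rods. & Definition~\ref{def:rods}\\
$H_\kappa$ & Homogeneous terms of the transverse length. & \eqref{eq:H}\\
\bottomrule
\end{tabular}}

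\end{document}
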